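\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\opt}{\textsc{Opt}}
\newcommand{\rev}{\textsc{Rev}}
\newcommand{\loss}{\textsc{Loss}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\hD}{\hat{D}}
\newcommand{\hbD}{\hat{\mathbf{D}}}
\newcommand{\one}{\mathbf{1}}

\title{Instance-optimal Sample Complexity of\\ Single-parameter Revenue Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the sample complexity of revenue maximization instance by instance, for every downward-closed feasibility constraint and every product distribution with finite means. It is governed by the \emph{overfitting gap} $\Delta_N$, the expected amount by which the optimal revenue of an $N$-sample empirical distribution exceeds the true optimal revenue. One parameter-free truthful auction, given $500N$ samples, loses at most $\Delta_N/2+O(T_N)$. Every learner with $N/500$ samples loses at least $\Delta_N/2-O(T_N)$ on a random $N$-point resample of the same distribution. Here $T_N$ is a tail term that cannot be dropped; it is at most $n/N$ for $n$ bidders with values in $[0,1]$. For such values, it follows that the auction is minimax optimal up to an absolute constant under each individual constraint. Earlier multi-bidder bounds were tight only for the worst distribution under the worst constraint of a class, and only up to logarithmic factors. The auction adds each bid to that bidder's samples before computing its virtual value. Both bounds follow from a single inequality about the revenue curve of one bidder.
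\end{abstract}

\section{Introduction}

A seller faces $n$ bidders with independent private values, and a constraint on which of them can be served together. If she knows the distribution $\bD=D_1\times\dots\times D_n$, she maximizes revenue by serving the feasible set of largest total ironed virtual value \cite{Myerson}. Cole and Roughgarden \cite{CR} asked how many samples can replace this knowledge. Guo, Huang, and Zhang \cite{GHZ} answered the question, up to logarithmic factors, for four standard families of distributions, using one algorithm that is not told the family. Chen, Huang, Majdi, and Yan \cite{CHMY} extended the answer for bounded values beyond matroid constraints. See Table~\ref{tab:before}.

These are worst-case answers. The lower bounds show that some specially built distribution is hard under some constraint. They do not tell a seller how much data her own market requires, or whether her algorithm wastes data on it. Which property of an instance determines its sample complexity? Can one algorithm be optimal on all instances at once? This paper answers both questions.

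\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}
\hline
Setting & Lower Bound & Upper Bound\\ \hline
Single item & $\Omega(n\epsilon^{-2})$ \cite{GHZ} & $\tilde O(n\epsilon^{-2})$ \cite{GHZ}\\ \hline
Worst downward-closed constraint of rank $k$ & $\Omega(nk\epsilon^{-2})$ \cite{GHZ} & $\tilde O(nk\epsilon^{-2})$ \cite{CHMY}\\ \hline
A given constraint, or a given distribution & \multicolumn{2}{c|}{no general characterization}\\ \hline
\end{tabular}
\caption{Earlier bounds for values in $[0,1]$ and additive loss $\epsilon$}
\label{tab:before}
\end{table}

\subsection{Previous Approaches}

\paragraph{Uniform Convergence.}
One line of work estimates the revenue of every auction in a rich class \cite{MR,DHP,GN}. It pays for the whole class, including auctions that are far from optimal on the instance at hand.

\paragraph{Shading.}
A second line lowers the empirical quantiles until the true distribution dominates the estimate, and then appeals to revenue monotonicity \cite{RS,GHZ,CHMY}. Shading gives the best known worst-case bounds, but it biases the virtual values. When one group of bidders can displace another, these biases add up. Proposition~\ref{prop:separation} gives instances on which the algorithm of \cite{GHZ} is quadratically worse than ours.

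\paragraph{Hand-built Hard Instances.}
The known lower bounds construct pairs of distributions that are hard to distinguish and call for different decisions \cite{CR,HMR,GHZ}. Each family and each constraint needs its own construction.

\subsection{Our Contributions}

Let $\hbD^N$ be the product of the bidders' empirical distributions on $N$ samples from $\bD$. We call it a \emph{resample} of $\bD$. Let $Q_{D_i}(u)$ be the value at upper quantile $u$ of $D_i$. Define the \emph{overfitting gap} and the \emph{tail term} by
\[
\Delta_N(\bD)=\E\,\opt(\hbD^N)-\opt(\bD),\qquad
T_N(\bD)=\sum_{i=1}^n\int_0^{1/N}Q_{D_i}(u)\,du .
\]
For values in $[0,1]$ we have $T_N\le n/N$. Our main results, Theorems~\ref{thm:upper} and~\ref{thm:lower}, hold for every downward-closed constraint, every $\bD$ with finite means, and every $N$:
\begin{align*}
\text{loss of our auction on $\bD$, with $500N$ samples}\;&\le\;\tfrac12\Delta_N(\bD)+O(T_N(\bD)),\\
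\text{loss of any learner on a random resample $\hbD^N$, with $N/500$ samples}\;&\ge\;\tfrac12\Delta_N(\bD)-O(T_N(\bD)).
\end{align*}
All losses are in expectation. The constants are absolute, and we have not optimized them.

No lower bound can hold at $\bD$ alone, since a learner could have the optimal auction for $\bD$ built in. Some perturbation is therefore necessary. Resampling is a mild one: it introduces no new values and moves quantiles only by sampling noise. Our lower bound holds even if the learner is told $\bD$.

For values in $[0,1]$, the two theorems identify
\[
N(\bD,\epsilon)=\min\{N\ge1:\Delta_N(\bD)\le\epsilon\}
\]
as the sample complexity of the instance, up to a constant factor and an additive $O(n/\epsilon)$. In words, \emph{a near-optimal auction becomes learnable when the empirical optimum stops overestimating the true one}. Table~\ref{tab:after} lists consequences.

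\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}
\hline
Setting & Upper Bound & Lower Bound\\ \hline
Any $\bD$, any constraint & $O(N(\bD,\epsilon)+n/\epsilon)$ & on resamples, up to $O(n/\epsilon)$\\ \hline
Any family closed under resampling & $O(\sup_{\bD}N(\bD,\epsilon)+n/\epsilon)$ & matching up to $O(n/\epsilon)$\\ \hline
All $\bD$, any given constraint & $O(\sup_{\bD}N(\bD,\epsilon)+n/\epsilon)$ & matching\\ \hline
All $\bD$, worst constraint of rank $k$ & $O(nk\epsilon^{-2})$ & matching \cite{GHZ}\\ \hline
\end{tabular}
\caption{Our bounds for values in $[0,1]$. One auction attains them all, with no logarithmic factors. The third row assumes that each bidder can be served alone and that $\epsilon<1/30$.}
\label{tab:after}
\end{table}

\paragraph{Our Algorithm.}
To score a bid, we add it to the bidder's samples and take its ironed virtual value in the enlarged empirical distribution. We then serve the feasible set of largest total score. The score is monotone in the bid, so the auction is truthful. A truthful bid is exchangeable with the samples, so the scores are distributed \emph{exactly} like the virtual values of an empirical distribution. The scoring rule has no parameters and does not depend on the constraint.

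\paragraph{Analysis via Convexity.}
The optimal revenue is jointly convex in the bidders' revenue curves. Linearizing it separates the bidders, and this is the only use we make of the constraint. It remains to compare revenue curves of a single bidder at a fixed sale probability.

\paragraph{Analysis via Amplification.}
A price chosen from data looks better on that data than it is. We show that a much noisier sample can be coupled to the same random price so that this apparent gain is several times larger. The coupling also changes the sale probability. We cancel that change using the higher or the lower of two independent copies of the price. The resulting inequality is Lemma~\ref{lem:amplify}.

\paragraph{Lower Bound Construction.}
A learner who sees a small part of a resample has a posterior mean that is close to $\bD$. The same inequality shows that the best auction for this posterior mean captures at most half of the overfitting gap, up to the tail term.

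\paragraph{Scope.}
We assume independent values, downward-closed constraints, and finite means. The regular and monotone hazard rate families are not closed under resampling, and their tail terms can be large. We do not replace the multiplicative bounds of \cite{GHZ} for those families.

\subsection{Other Related Works}

For a single buyer, Hanneke, Kalavasis, Moran, and Velegkas \cite{HKMV} study asymptotic rates on a fixed distribution, with constants that depend on the distribution. Jin, Tang, Wang, and Zhang \cite{JTWZ} remove the logarithmic factors from the single-buyer bounds for several families.

Inserting the test point into the data before an isotonic fit is the idea of Venn--Abers predictors \cite{VP}. Exchangeability between a bid and samples also underlies replica-based mechanisms \cite{HKM,HT}. The threshold payment of our auction generalizes the ``strategic price'' that Lavi, Sattath, and Zohar \cite{LSZ} use to measure manipulation in blockchain fee markets.

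The upward bias of an empirical optimum is classical in stochastic programming \cite{MMW}. Our notion of optimality follows local minimax theory \cite{CL,ZCDL}. For classification, Dughmi and Pour \cite{DP} also compare a learner's error on a distribution with optimal errors on its empirical distributions. Suprema over couplings, as in Lemma~\ref{lem:sqrt}, go back to Fernique \cite{Fernique}.

\section{Preliminaries}

\subsection{Model}

Bidder $i$ has a value $v_i\ge0$ drawn independently from $D_i$, which has a finite mean. The constraint is a nonempty compact convex set $\X\subseteq[0,1]^n$ of allocation vectors. It is \emph{downward closed}: $0\le x'\le x\in\X$ implies $x'\in\X$. A downward-closed set system is represented by the convex hull of its indicator vectors. The \emph{rank} of $\X$ is $\max_{x\in\X}\sum_ix_i$.

A mechanism is \emph{truthful} if it is dominant-strategy incentive compatible and individually rational, with nonnegative payments. Let $\opt(\bD)$ be the largest expected revenue of a truthful mechanism. A \emph{learner} knows $\X$, receives i.i.d.\ value profiles from $\bD$, and outputs a truthful mechanism. Its \emph{loss} is $\opt(\bD)$ minus its expected revenue, averaged over the samples. The shortfall is nonnegative for every sample, so Markov's inequality converts our upper bounds into bounds that hold with constant probability.

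For $y\ge0$, let $h(y)=\max_{x\in\X}\langle x,y\rangle$, and let $x(y)$ be the lexicographically smallest maximizer. Then $x_i(y)$ is nondecreasing in $y_i$, and $x_i(y)=0$ when $y_i=0$. Throughout, $C$ is an absolute constant that may change between occurrences.

\paragraph{Myerson's Optimal Auction.}
An \emph{offer} is a set $O=[p,\infty)$ or $O=(p,\infty)$ with $p\ge0$. Its price is $p(O)=p$, and a bidder buys if her value lies in $O$. For a distribution $\nu$ with finite mean and a \emph{cost} $c\ge0$, let
\[
\Pi_\nu(c)=\max_{p\ge c}\;(p-c)\,\nu([p,\infty)).
\]
A maximizing $p$ is \emph{optimal at cost $c$}. The nonnegative ironed virtual value is
\[
\phi_\nu(v)=\sup\big(\{0\}\cup\{c>0:\text{some price $p\le v$ is optimal for $\nu$ at cost $c$}\}\big).
\]
A \emph{cutoff of level $c$} is a set $U=(c,\infty)$ with $c\ge0$, or $U=[c,\infty)$ with $c>0$.

The lowest optimal price is nondecreasing and left-continuous in $c$. By the envelope theorem, its sale probability is $-\Pi_\nu'(c)$ almost everywhere. This gives (a)--(c) of the following standard lemma, and (d) is Myerson's theorem.

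\begin{lemma}[\cite{Myerson,BR}]\label{lem:myerson}
\leavevmode
\begin{enumerate}
\item[(a)] For $c>0$, we have $\phi_\nu(v)\ge c$ if and only if some price $p\le v$ is optimal at cost $c$. Also $\phi_\nu$ is nondecreasing and $\phi_\nu(v)\le v$.
\item[(b)] $\E_{v\sim\nu}(\phi_\nu(v)-c)^+=\Pi_\nu(c)$.
\item[(c)] If $U$ is a cutoff of level $c$, then $O=\phi_\nu^{-1}(U)$ is an offer with $p(O)\ge c$ and $(p(O)-c)\nu(O)=\Pi_\nu(c)$.
\item[(d)] $\opt(\nu_1\times\dots\times\nu_n)=\E\,h\big(\phi_{\nu_1}(v_1),\dots,\phi_{\nu_n}(v_n)\big)$, where $v_i\sim\nu_i$.
\end{enumerate}
\end{lemma}

\subsection{Technical Preliminaries}

\paragraph{Revenue Curves.}
Let $Y\ge0$ be integrable, and let $Q_Y$ be its nonincreasing quantile function. Put
\[
L_Y(q)=\int_0^qQ_Y(u)\,du=\inf_{c\ge0}\big\{\E(Y-c)^++cq\big\}.
\]
For a \emph{random} distribution $\mu$, let $Y_\mu=\phi_\mu(v)$, where we first draw $\mu$ and then $v\sim\mu$. Write $L_\mu=L_{Y_\mu}$. Lemma~\ref{lem:myerson}(b) gives
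\begin{equation}\label{eq:dual}
L_\mu(q)=\inf_{c\ge0}\big\{\E\,\Pi_\mu(c)+cq\big\}.
\end{equation}
If $U$ is a cutoff of level $c$ and $q=\Pr[Y_\mu\in U]$, then
\begin{equation}\label{eq:tangent}
L_\mu(q)=\E\big[Y_\mu\one\{Y_\mu\in U\}\big]=\E\,\Pi_\mu(c)+cq .
\end{equation}
For independent $\mu_1,\dots,\mu_n$, Lemma~\ref{lem:myerson}(d) gives $\E\,\opt(\mu_1\times\dots\times\mu_n)=\E\,h(Y_{\mu_1},\dots,Y_{\mu_n})$.

\begin{lemma}[Linearization]\label{lem:linear}
Let $Y$ and $Y'$ each have independent, nonnegative, integrable coordinates. Let $\theta$ be uniform on $[0,1]$ and independent of $Y$. Put
\[
U_i=\{y\ge0:x_i(y,Y_{-i})>\theta\},\qquad q_i=\Pr[Y_i\in U_i\mid U_i].
\]
Then $U_i$ is empty or a cutoff, it is independent of $Y_i$, and
\[
\E\,h(Y)=\sum_i\E\,L_{Y_i}(q_i),\qquad \E\,h(Y')\ge\sum_i\E\,L_{Y'_i}(q_i).
\]
Moreover, $\sum_i\E q_i$ is at most the rank of $\X$.
\end{lemma}

\begin{proof}
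The claims about $U_i$ follow from the properties of $x(\cdot)$. Write $Y_i=Q_{Y_i}(u_i)$ and $Y'_i=Q_{Y'_i}(u_i)$ with the same independent uniform variables $u_i$. Given $U_i$, the event $Y_i\in U_i$ agrees almost surely with $u_i\le q_i$. Hence
\[
\E[x_i(Y)Y_i']=\E[Y'_i\one\{u_i\le q_i\}]=\E\,L_{Y'_i}(q_i).
\]
Now use $h(Y')\ge\langle x(Y),Y'\rangle$, which is an equality for $Y'=Y$. Finally, $\E q_i=\E x_i(Y)$.
\end{proof}

When we discuss one bidder with distribution $D$, we write $\hD^j$ for the empirical distribution of $j$ samples, and
\[
\Pi=\Pi_D,\qquad \Pi_j=\E\,\Pi_{\hD^j},\qquad R=L_D,\qquad L_j=L_{\hD^j}.
\]
The map $\nu\mapsto\Pi_\nu(c)$ is convex, and $\hD^{j+1}$ is the average of its leave-one-out versions. So $\Pi\le\Pi_{j+1}\le\Pi_j$, and therefore $R\le L_{j+1}\le L_j$. By Lemma~\ref{lem:linear}, $\Delta_N$ is nonnegative and nonincreasing in $N$.

\paragraph{The Empirical Process.}
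Write the samples as $Q_D(u_1),\dots,Q_D(u_j)$ with independent uniform variables $u_l$. Let $Z_j(x)=\frac1j\#\{l:u_l\le x\}-x$. The preimage of an offer $O$ under $Q_D$ is an initial interval of length $D(O)$, with or without its endpoint. So almost surely, for all offers $O$,
\begin{equation}\label{eq:process}
\big|\hD^j(O)-D(O)-Z_j(D(O))\big|\le1/j .
\end{equation}
Appendix~\ref{app:proofs} derives the next two lemmas from standard results. Let $d(x,x_0)$ be the distance from $x$ to the set $\{0,x_0,1\}$.

\begin{lemma}\label{lem:local}
For every $x_0\in[0,1]$ and every $[0,1]$-valued $X$, however it depends on $Z_j$,
\[
\E|Z_j(X)-Z_j(x_0)|\le C\Big(\sqrt{\E|X-x_0|/j}+1/j\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:coupling}
For every $j\ge1$ and $x_0\in[0,1]$, one can couple $Z_j$ with a Brownian bridge $W$ and a variable $\xi\ge0$ with $\E\xi\le C$ so that
\[
\big|jZ_j(x)-\sqrt j\,W(x)\big|\le\xi+\tfrac18\sqrt{j\,d(x,x_0)}\qquad\text{for all }x\in[0,1].
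\]
\end{lemma}

\section{Upper Bounds}

\subsection{Augmented Empirical Myerson}

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Augmented Empirical Myerson.} The input is $M$ samples and a bid $b_i$ for each bidder $i$.
\begin{enumerate}
\item Let $\nu_i$ be the uniform distribution on the $M+1$ numbers consisting of bidder $i$'s samples and $b_i$. Her \emph{score} is $\psi_i(b_i)=\phi_{\nu_i}(b_i)$.
\item Allocate according to $x\big(\psi_1(b_1),\dots,\psi_n(b_n)\big)$.
\item Charge the threshold payments of this allocation rule.
\end{enumerate}
\end{minipage}}
\end{center}

Computing the allocation takes one concave hull per bidder and one welfare maximization over $\X$. Let $\loss_M(\bD)$ be the loss of this auction.

\begin{theorem}\label{thm:upper}
There is an absolute constant $K$ with the following property. For every downward-closed $\X$, every product distribution $\bD$ with finite means, and all integers $N\ge1$ and $M\ge500N$, Augmented Empirical Myerson is truthful, and
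\[
\loss_M(\bD)+\tfrac32\Delta_{M+1}(\bD)\;\le\;\tfrac12\Delta_N(\bD)+K\,T_N(\bD).
\]
\end{theorem}

We first record three properties of one bidder's score $\psi$.

\begin{lemma}\label{lem:score}
Let $s_{\max}$ be the largest of the bidder's $M$ samples.
\begin{enumerate}
\item[(a)] The score $\psi$ is nondecreasing.
\item[(b)] If $v\sim D$ is independent of the samples, then $\psi(v)$ has the law of $Y_{\hD^{M+1}}$.
\item[(c)] If $U$ is a cutoff of level $c$, then $O=\psi^{-1}(U)$ is an offer with $p(O)\ge c$, and
\[
(p(O)-c)\,\hD^M(O)\ge\Pi_{\hD^M}(c)-s_{\max}/M .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose $\psi(b)\ge c>0$ and $b'>b$. With bid $b$, some price $p\le b$ is optimal at cost $c$. Raising the bid to $b'$ changes the profit only of prices in $(b,b']$. So some optimal price is at most $b'$, and $\psi(b')\ge c$.

(b) Given the multiset of all $M+1$ numbers, $v$ is a uniformly random member of it.

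(c) We have $\psi(b)\le b$, with equality for $b\ge s_{\max}$. Together with (a), this shows that $O$ is an offer with price at least $c$. Let $f(c')=M\,\Pi_{\hD^M}(c')$, and let $J$ be the number of samples in $O$. We may assume $f(c)>0$.

Take $b\in O$ and $c'\in U$ with $c'\le\psi(b)$. With bid $b$, some price $p\le b$ is optimal at cost $c'$. Lowering the bid to $p$ preserves the profit of $p$ and raises no other profit. So $\psi(p)\ge c'$, that is, $p\in O$. Adding a point to the samples cannot lower the optimal total profit, so
\[
f(c')\le(p-c')\big(\#\{\text{samples}\ge p\}+1\big)\le(b-c')(J+1).
\]
Letting $b$ tend to $p(O)$ and $c'$ tend to $c$ gives $f(c)\le(p(O)-c)(J+1)$.

It remains to show $p(O)\le s_{\max}$. Choose $c'\in U$ with $f(c')>0$, and let $p$ be optimal for the samples at cost $c'$. Then $p$ is a sample value. A bid of $p$ raises the profit of $p$ and of no higher price. So $\psi(p)\ge c'$ and $p\in O$.
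\end{proof}

Fix the other bids and samples, and define $U_i$ from the other scores as in Lemma~\ref{lem:linear}. Then bidder $i$'s allocation and payment are those of the offer $\psi_i^{-1}(U_i)$, averaged over $\theta$. There is no sale when $U_i$ is empty. In particular, the auction is truthful.

\subsection{Meta Analysis}

This subsection concerns a single bidder. It is used for both the upper and the lower bound.

\subsubsection*{Step 1: A Square-root Law for Overfitting}

Fix the law of a pair $(a,X)\in[0,1]^2$. Think of $a$ as the markup of a random offer and of $X$ as its true sale probability. Define
\[
B_j=\sup\E[a\,Z_j(X)],\qquad \beta=\sup\E[a\,W(X)].
\]
The suprema range over all couplings of $(a,X)$ with $Z_j$ and with a Brownian bridge $W$, respectively.

\begin{lemma}\label{lem:sqrt}
For every $j\ge1$,
\[
\frac{\beta}{2\sqrt j}-\frac Cj\;\le\;B_j\;\le\;\frac{3\beta}{2\sqrt j}+\frac Cj .
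\]
\end{lemma}

\begin{proof}
Draw two independent copies $(a,X)$ and $(a',X')$, independently of $W$. Select the first if $aW(X)>a'W(X')$ and the second if the reverse holds, with a fair coin for ties. Given the two pairs, each is selected with probability $1/2$, because $W$ is symmetric. So the selected pair has the prescribed law, and
\[
\beta\ge\tfrac12\,\E\big|aW(X)-a'W(X')\big| .
\]
The conditional variance of $W(x)$ given $W(x')$ is $x(x'-x)/x'$ for $x<x'$, and $(x-x')(1-x)/(1-x')$ for $x>x'$. Both are at least $d(x,x')/2$. Given the two pairs, $aW(X)-a'W(X')$ is therefore a centered Gaussian with variance at least $a^2d(X,X')/2$. Thus
\[
\beta\ge\frac1{2\sqrt\pi}\,\E\big[a\sqrt{d(X,X')}\big].
\]
Hence some constant $x_0$ satisfies $\E\big[a\sqrt{d(X,x_0)}\big]\le4\beta$.

Apply Lemma~\ref{lem:coupling} with this $x_0$. Any coupling of $(a,X)$ with one of $Z_j$ and $W$ can be glued to that coupling. Then
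\[
\big|\sqrt j\,\E[aZ_j(X)]-\E[aW(X)]\big|\le C/\sqrt j+\beta/2 .
\]
Taking suprema gives both bounds.
\end{proof}

\subsubsection*{Step 2: Amplification at a Fixed Sale Probability}

\begin{lemma}[Amplification]\label{lem:amplify}
Let $D$ have a finite mean, let $N\ge1$, and put $t=\int_0^{1/N}Q_D(u)\,du$. Let $\mu=(1-\lambda)D+\lambda\hD^j$, where $\lambda\in(0,1]$ and
\[
\frac{\lambda^2}j\le\frac1{500N},\qquad\frac\lambda j\le\frac1N .
\]
Fix $c\ge0$. Let $O$ be a random offer with $p(O)\ge c$, depending arbitrarily on the $j$ samples. Let $q$ be either $\E\,D(O)$ or $\E\,\mu(O)$. Define
\[
\ell=\Pi(c)+cq,\qquad r=\Pi(c)-\E\big[(p(O)-c)D(O)\big],\qquad g=\E\big[(p(O)-c)(\mu(O)-D(O))\big].
\]
Then
\[
R(q)\ge\ell-2r-Ct,\qquad\qquad L_N(q)\ge\ell+\tfrac72g-\tfrac32r-Ct .
\]
\end{lemma}

Here $r\ge0$ is the true regret of the offer, and $g$ is its apparent gain from the noise in $\mu$.

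\begin{proof}
First suppose that $c$, the values, and the prices all lie in $[0,1]$. We prove the two inequalities with $1/N$ in place of $t$. Put $a=p(O)-c$, $X=D(O)$, and $q_0=\E X$. Let $O'$ be an independent copy of $O$, and let $s=\frac12\E|D(O)-D(O')|$.

\emph{Sale probabilities move little.}
Choose a constant $x_0$ with $\E|X-x_0|\le2s$. Note that $\E Z_l(x_0)=0$. By \eqref{eq:process}, Lemma~\ref{lem:local}, and the AM--GM inequality, every coupling of $O$ with $l$ samples satisfies
\begin{equation}\label{eq:shift}
\big|\E\,\hD^l(O)-q_0\big|\le s/3+C/l .
\end{equation}
Taking $l=j$ and using $\lambda/j\le1/N$, we get $|q-q_0|\le s/3+C/N$.

We will use \eqref{eq:dual}, where it suffices to consider costs $c'\in[0,1]$. Fix such a $c'$ and put $\delta=c'-c$, so that $|\delta|\le1$. For any random distribution $\nu$ and any random offer $P$ coupled with it,
\begin{equation}\label{eq:test}
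\E\,\Pi_\nu(c')+c'q\;\ge\;\E\big[(p(P)-c)\nu(P)\big]+cq+\delta\big(q-\E\,\nu(P)\big).
\end{equation}
We apply this inequality twice.

\emph{The lower or the higher of two prices.}
Offers are nested, so $O\cup O'$ and $O\cap O'$ are $O$ and $O'$ in some order. Their expected sale probabilities under $D$ are $q_0+s$ and $q_0-s$. Their regrets at cost $c$ are nonnegative and sum to $2r$, so each is at most $2r$. Use \eqref{eq:test} with $\nu=D$, taking $P=O\cap O'$ if $\delta\ge0$ and $P=O\cup O'$ otherwise. This gives
\begin{equation}\label{eq:first}
\Pi(c')+c'q\;\ge\;\ell-2r+|\delta|\big(s-|q-q_0|\big)\;\ge\;\ell-2r+\tfrac23|\delta|s-C/N .
\end{equation}
Minimizing over $c'$ proves the inequality for $R(q)$.

\emph{The same offer on a noisier sample.}
Apply Lemma~\ref{lem:sqrt} to the law of $(a,X)$. By \eqref{eq:process} and the two conditions on $\lambda$,
\[
7g\le7\lambda\Big(B_j+\frac1j\Big)\le\frac{10.5\,\beta}{\sqrt{500N}}+\frac CN\le\frac{\beta}{2\sqrt N}+\frac CN\le B_N+\frac {C}N .
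\]
So we can couple $O$ with $N$ samples, keeping the law of $O$, so that $\E\big[a(\hD^N(O)-D(O))\big]\ge7g-C/N$. By \eqref{eq:shift}, this coupling has $|q-\E\,\hD^N(O)|\le2s/3+C/N$. Use \eqref{eq:test} with $\nu=\hD^N$ and $P=O$ to get
\begin{equation}\label{eq:second}
\Pi_N(c')+c'q\;\ge\;\ell-r+7g-\tfrac23|\delta|s-C/N .
\end{equation}
Since $\Pi_N\ge\Pi$, we may average \eqref{eq:first} and \eqref{eq:second} as lower bounds on $\Pi_N(c')+c'q$. The terms involving $\delta$ cancel. Minimizing over $c'$ proves the inequality for $L_N(q)$.

\emph{General distributions.}
Let $H=Q_D(1/N)$. Then $H/N\le t$ and $\E_{v\sim D}[v\one\{v>H\}]\le t$. Cap all values and samples at $H$. Whenever $O\subseteq(H,\infty)$, replace $O$ by $(H,\infty)$, which now sells nothing. Every other offer contains $[H,\infty)$, so capping does not change its sale probability. Let a star mark the quantities of the capped problem.

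Both inequalities hold for the starred quantities with error $CH/N\le Ct$. This follows from the first case by scaling. It is trivial if $c>H$ or $H=0$, since then $\ell^*=r^*=g^*=0$.

An offer contained in $(H,\infty)$ earns at most $\int_{(H,\infty)}v\,d\nu$ under any distribution $\nu$. This quantity has expectation at most $t$ both for $\nu=D$ and for $\nu=\mu$. Consequently
\[
0\le\Pi(c)-\Pi^*(c)\le t,\qquad q^*\le q,\qquad c(q-q^*)\le t,\qquad|r-r^*|\le t,\qquad|g-g^*|\le t .
\]
Finally, capping can only lower a revenue curve, and revenue curves are nondecreasing. So $R(q)\ge R^*(q^*)$ and $L_N(q)\ge L_N^*(q^*)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

Apply Lemma~\ref{lem:linear} to the scores $Y_i=\psi_i(v_i)$. By Lemma~\ref{lem:score}(b),
\[
\E\,h(Y)=\opt(\bD)+\Delta_{M+1}.
\]
Fix a bidder, drop her index, and condition on her set $U$. This set is independent of her samples and her value. Suppose it is a cutoff of level $c$, and let $O=\psi^{-1}(U)$. Her value is independent of $O$, so
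\[
q=\Pr[Y\in U]=\E\,D(O).
\]
Define $\ell,r,g,t$ as in Lemma~\ref{lem:amplify}, with $j=M$ and $\lambda=1$. Her expected payment is
\[
\pi=\E[p(O)D(O)]=\ell-r .
\]
With $H=Q_D(1/N)$, we have $\E\,s_{\max}/M\le H/N+\E(v-H)^+=t$. So Lemma~\ref{lem:score}(c) gives
\[
\Pi(c)+g-r=\E\big[(p(O)-c)\hD^M(O)\big]\ge\Pi_M(c)-t .
\]
Since $\Pi\le\Pi_{M+1}\le\Pi_M$, this and \eqref{eq:tangent} yield
\[
g-r\ge-t,\qquad L_{M+1}(q)=\Pi_{M+1}(c)+cq\le\ell+g-r+t .
\]
By Lemma~\ref{lem:amplify}, therefore,
\[
3L_{M+1}(q)-2\pi\;\le\;\ell+3g-r+3t\;\le\;\ell+\tfrac72g-\tfrac32r+\tfrac72t\;\le\;L_N(q)+Ct .
\]
The inequality between the two ends also holds when $U$ is empty, since then $q=\pi=0$.

Take expectations over $U$ and sum over the bidders. Apply Lemma~\ref{lem:linear} with $Y'_i=Y_{\hD_i^N}$. We obtain
\[
3\big(\opt(\bD)+\Delta_{M+1}\big)-2\big(\opt(\bD)-\loss_M\big)\le\opt(\bD)+\Delta_N+C\,T_N ,
\]
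which rearranges to the theorem. \qed

\medskip
The bound can be estimated from data. Given $M+1$ profiles, compute their empirical optimal revenue. Subtract the revenue of our auction when the first $M$ profiles are the samples and the last is the bid profile. The difference has expectation $\loss_M+\Delta_{M+1}$, which lies between $\loss_M$ and $\frac12\Delta_N+KT_N$.

\section{Lower Bounds}

\begin{theorem}\label{thm:lower}
There is an absolute constant $K$ with the following property. Fix a downward-closed $\X$, a product distribution $\bD$ with finite means, and integers $N\ge1$ and $m\le N/500$. Draw a resample $\bD'=\hbD^N$. Every learner that knows $\bD$ and receives $m$ samples from $\bD'$ has loss on $\bD'$ at least
\[
\tfrac12\Delta_N(\bD)-K\,T_N(\bD),
\]
in expectation over $\bD'$.
\end{theorem}

Below, $K$ denotes a constant that works in both theorems.

\subsection{Meta Hard Instance}

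The hard instance is the resample itself. For each bidder $i$, it consists of $N$ hidden points drawn independently from $D_i$. The learner sees the points at $m$ independent uniformly random indices.

The instance is close to $\bD$. Its support lies in that of $\bD$. By the Dvoretzky--Kiefer--Wolfowitz inequality \cite{Massart}, with probability at least $1-1/N$ all its marginal distribution functions are uniformly within $\sqrt{\ln(2nN)/(2N)}$ of those of $\bD$. For values in $[0,1]$, the exceptional event contributes at most $n/N$ to the loss. So every learner loses at least $\frac12\Delta_N-O(n/N)$ on some fixed distribution in this neighborhood.

\subsection{Proof of Theorem~\ref{thm:lower}}

For each bidder, extend the sampled indices to a set of exactly $m$ distinct indices, independently of the values. Reveal these indices and their points. This can only help the learner. The unrevealed points remain independent draws from $D_i$. So the distributions $D_i'$ are conditionally independent, with conditional means
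\[
\mu_i=(1-\lambda)D_i+\lambda\hD_i^m,\qquad\lambda=m/N .
\]
The revenue of a fixed mechanism is linear in each marginal. The learner's conditional expected revenue is thus the revenue of its mechanism on $\mu_1\times\dots\times\mu_n$, which is at most $\opt(\mu_1\times\dots\times\mu_n)$. Since $\E\,\opt(\bD')=\opt(\bD)+\Delta_N$, it suffices to prove
\begin{equation}\label{eq:posterior}
\E\,\opt(\mu_1\times\dots\times\mu_n)\le\opt(\bD)+\tfrac12\Delta_N+C\,T_N .
\end{equation}
This is immediate for $m=0$. For $m\ge1$, Lemma~\ref{lem:amplify} applies with $j=m$, because $\lambda^2/m=m/N^2\le1/(500N)$ and $\lambda/m=1/N$.

Apply Lemma~\ref{lem:linear} to $Y_i=Y_{\mu_i}$. Fix a bidder and condition on her set $U$. Suppose it is a cutoff of level $c$. Let $O=\phi_\mu^{-1}(U)$, so that $q=\E\,\mu(O)$. By Lemma~\ref{lem:myerson}(c), Jensen's inequality, and \eqref{eq:tangent},
\[
g-r=\E\,\Pi_\mu(c)-\Pi(c)\ge0,\qquad L_\mu(q)=\ell+g-r .
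\]
Adding the two inequalities of Lemma~\ref{lem:amplify} gives
\[
R(q)+L_N(q)\;\ge\;2\ell+\tfrac72(g-r)-Ct\;\ge\;2L_\mu(q)-Ct .
\]
The inequality between the two ends also holds when $U$ is empty. Take expectations and sum over the bidders. By Lemma~\ref{lem:linear}, the left side sums to at most $2\opt(\bD)+\Delta_N$. The right side sums to $2\,\E\,\opt(\mu_1\times\dots\times\mu_n)-CT_N$. This proves \eqref{eq:posterior}. \qed

\subsection{The Tail Term Is Necessary}

\begin{proposition}\label{prop:tail}
Suppose $\X$ contains every unit vector, and let $m\ge n$. There is a family of product distributions on $[0,1]^n$ such that each member has $\Delta_N=0$ for all $N$, yet every learner with $m$ samples loses at least $n/(30m)$ on some member.
\end{proposition}

\begin{proof}
For $z\in\{\frac12,1\}^n$, let bidder $i$ have value $z_i$ with probability $1/(4m)$, and value $0$ otherwise. For this distribution and all its resamples, the optimal revenue equals the optimal welfare $\E\,h(v)$. Welfare is linear in each marginal, so $\Delta_N=0$.

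Draw $z$ uniformly. The loss is the expectation of $h(v)$ minus the payments, a nonnegative quantity. Consider the event that bidder $i$ alone has a positive value and that all her samples are zero. These $n$ events are disjoint, and each has probability at least $\frac1{4m}\cdot\frac34\cdot\frac34$. On such an event, the mechanism is independent of $z_i$. So the expected payment is at most $1/2$, while the expected welfare is $3/4$. The total loss is at least $9n/(256m)\ge n/(30m)$.
\end{proof}

\section{Sample Complexity of Specific Settings}

In this section all values lie in $[0,1]$, so $T_N\le n/N$.

\subsection{Every Constraint and Every Family Closed under Resampling}

A family $\F$ of product distributions is \emph{closed under resampling} if all resamples of its members almost surely belong to it. One example is the family of all distributions with $D_i$ supported in a prescribed set $V_i\subseteq[0,1]$. Let $m^*(\F,\epsilon)$ be the least number of samples with which some learner has loss at most $\epsilon$ on all of $\F$. That learner may be tailored to $\F$, $\X$, and $\epsilon$.

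\begin{corollary}\label{cor:main}
Let $\X$ be downward closed and let $0<\epsilon\le n$.
\begin{enumerate}
\item[(a)] For every $\bD$, Augmented Empirical Myerson has loss at most $\epsilon$ once it has $C\big(N(\bD,\epsilon)+n/\epsilon\big)$ samples.
\item[(b)] If $\F$ is closed under resampling, then
\[
m^*(\F,\epsilon)+n/\epsilon=\Theta\Big(\sup_{\bD\in\F}N(\bD,\epsilon)+n/\epsilon\Big).
\]
\item[(c)] Let $\F$ be the family of all product distributions on $[0,1]^n$. If $\X$ contains every unit vector and $\epsilon<1/30$, then the auction has loss at most $\epsilon$ on all of $\F$ with $O(m^*(\F,\epsilon))$ samples.
\end{enumerate}
All the constants are absolute.
\end{corollary}

\begin{proof}
(a) Apply Theorem~\ref{thm:upper} with $N=\lceil\max\{N(\bD,\epsilon),2Kn/\epsilon\}\rceil$.

(b) One direction follows from (a). For the other, let $N=\lceil\max\{500m^*,10Kn/\epsilon\}\rceil$ and $\bD\in\F$. The optimal learner has loss at most $\epsilon$ on almost every resample of $\bD$. So Theorem~\ref{thm:lower} gives $\Delta_N(\bD)\le2.2\epsilon$. Theorem~\ref{thm:upper} then gives
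\[
\Delta_{500N+1}(\bD)\le\tfrac13\Delta_N(\bD)+\tfrac23Kn/N\le\epsilon .
\]

(c) Proposition~\ref{prop:tail}, applied with $m=\max\{m^*,n\}$, shows that $m^*\ge n/(30\epsilon)$. Combine this with (a) and (b).
\end{proof}

\subsection{Explicit Rates}

Define the \emph{width} $w(\X)=\E\,h(u_1^{-1/2},\dots,u_n^{-1/2})$, where the $u_i$ are independent and uniform on $[0,1]$.

\begin{proposition}\label{prop:rates}
\leavevmode
\begin{enumerate}
\item[(a)] For every $\bD$, we have $\Delta_N\le C\big(w(\X)/\sqrt N+n/N\big)$. If $\X$ has rank $k$, then $w(\X)\le2\sqrt{nk}$.
\item[(b)] Suppose each $Q_{D_i}$ is strictly decreasing and $\Lambda$-Lipschitz, and each $x\mapsto xQ_{D_i}(x)$ is $\kappa$-strongly concave. Then $\Delta_N=O_{\kappa,\Lambda}(nN^{-2/3})$ for every $\X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:linear} to $Y_i=Y_{\hD_i^N}$. It bounds $\Delta_N$ by the sum over the bidders of $\E[L_N(q)-R(q)]$. Fix a bidder and a cutoff $U$ of level $c\le1$; in all other cases $q=0$. Let $O=\phi_{\hD^N}^{-1}(U)$, $X=D(O)$, and $q=\E\,\hD^N(O)$. Then $L_N(q)=\E[p(O)\hD^N(O)]$. By \eqref{eq:dual}, $R(\E X)\ge\E[p(O)X]$. Also, $R$ is $1$-Lipschitz.

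(a) Put $e=\E|\hD^N(O)-X|$. The facts above give $L_N(q)-R(q)\le2e$. By \eqref{eq:process} and Lemma~\ref{lem:local} with $x_0=0$, we have $e\le C\big(\sqrt{(q+e)/N}+1/N\big)$. Hence $e\le C\big(\sqrt{q/N}+1/N\big)$.

The variable $Y_i'=u_i^{-1/2}$ has $L_{Y'_i}(q)=2\sqrt q$. So Lemma~\ref{lem:linear} gives $2\sum_i\E\sqrt{q_i}\le w(\X)$, which proves the first claim. Applying that lemma to $Y'$ itself, with its own $q_i'$, gives $w(\X)=2\sum_i\E\sqrt{q_i'}\le2\sqrt{nk}$ by Cauchy--Schwarz.

(b) Write $Q=Q_D$. We may assume $c<Q(0)$, since otherwise $q=0$. Then $p(O)=Q(X)$. Let $x^*$ maximize $x(Q(x)-c)$, and put $\sigma^2=\E(X-x^*)^2$. Define $r$ and $g$ as in Lemma~\ref{lem:amplify}, with $\mu=\hD^N$.

Strong concavity gives $r\ge\kappa\sigma^2/2$, and $g-r=\Pi_N(c)-\Pi(c)\ge0$. Subtracting the mean-zero variable $(Q(x^*)-c)Z_N(x^*)$ and using Lemma~\ref{lem:local}, we get
\[
g\le\tfrac1N+\E|Z_N(X)-Z_N(x^*)|+\Lambda\,\E\big[|X-x^*|\,|Z_N(x^*)|\big]=O_\Lambda\big(\sqrt{\sigma/N}+1/N\big).
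\]
It follows that $\sigma=O(N^{-1/3})$ and $g=O(N^{-2/3})$. Lemma~\ref{lem:local} also gives $|q-\E X|=O(N^{-2/3})$. Finally, the facts above give $L_N(q)-R(q)\le g+2|q-\E X|$.
\end{proof}

Part (a) shows that $O(nk\epsilon^{-2})$ samples suffice for expected loss $\epsilon\le k$ under every downward-closed constraint of rank $k$. This matches the lower bound of \cite{GHZ} for $k$ units and $n\ge2k$.

Particular constraints can be much easier. Suppose the bidders form groups of size $k$, and only subsets of a single group are feasible. Truncate each $u_i^{-1/2}$ at $\sqrt n$. The total expected excess is at most $\sqrt n$. Each truncated term has mean at most $2$ and variance at most $1+\ln n$. Bounding the largest deviation of a group sum by the root of the sum of squares gives
\[
w(\X)\le2k+\sqrt n+\sqrt{n(1+\ln n)} .
\]
For $k=\sqrt n$, therefore, $O(n\epsilon^{-2}\log n)$ samples suffice, whereas the rank bound is $n^{3/2}\epsilon^{-2}$.

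\subsection{A Separation from Shading}

Given $m$ samples, the dominated empirical Myerson auction \cite{GHZ} replaces each empirical sale probability $\hat q$ of a positive price by
\[
\max\Big\{0,\ \hat q-\sqrt{2\hat q(1-\hat q)\eta}-4\eta\Big\},\qquad\eta=\frac{\ln(2mn/\delta)}m .
\]
It then runs the optimal auction for the resulting distribution. Fix any $\delta\in(0,1)$.

\begin{proposition}\label{prop:separation}
For every sufficiently small $\gamma>0$, there are an instance and a target $\epsilon$ such that Augmented Empirical Myerson has loss at most $\epsilon$ with $O(1/\gamma)$ samples, while dominated empirical Myerson has loss more than $\epsilon$ for every $m\in[1/\gamma,1/\gamma^2]$.
\end{proposition}

\begin{proof}
Take two groups $A$ and $B$, each of size $k=\lceil\gamma^{-3}\rceil$. The feasible sets are the subsets of a single group. Values in $A$ are uniform on $\{\frac34,1\}$. Values in $B$ equal $\frac34+\gamma$. Then $\opt(\bD)\ge k(\frac34+\gamma)$. Let $\epsilon=\gamma k/2$.

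For a bidder in $A$, let $\hat q$ be the fraction of her samples that equal $1$. Her empirical virtual value $Y_{\hD^N}$ has mean $\E\max\{\frac34,\hat q\}\le\frac34+e^{-N/8}$. For $N\ge1/\gamma$, this is at most $\frac34+\gamma$. So $\Delta_N$ is at most the standard deviation of the total virtual value of $A$, which is at most $\sqrt k/2=o(\epsilon)$. Since $T_N\le2k/N$, Theorem~\ref{thm:upper} proves the first claim.

Now let $m\in[1/\gamma,1/\gamma^2]$. As $\gamma\to0$, we have $\eta\to0$ and $\sqrt\eta/\gamma\to\infty$, uniformly in $m$. Except with probability $O(\eta)$, a given bidder in $A$ has $|\hat q-\frac12|\le\sqrt\eta$. In that case the shaded sale probability of price $1$ is $\tilde q=\hat q-\sqrt{\eta/2}+O(\eta)$. The value $1$ then has virtual value $1$, and the value $\frac34$ has virtual value
\[
\frac34-\frac14\cdot\frac{\tilde q}{1-4\eta-\tilde q}=\frac12-\Big(\hat q-\frac12\Big)+\sqrt{\eta/2}+O(\eta).
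\]
Her mean virtual value is therefore $\frac34+\sqrt{\eta/8}+O(\eta)\ge\frac34+2\gamma$.

Virtual values in $B$ are at most $\frac34+\gamma$. By Hoeffding's inequality, the auction serves $B$ with probability at most $e^{-2k\gamma^2}\le e^{-2/\gamma}$. No truthful mechanism collects more than the monopoly revenue $\frac34$ from a bidder in $A$. So the loss is at least $k(\gamma-e^{-2/\gamma})>\epsilon$.
\end{proof}

\appendix

\section{Missing Proofs in Section 2}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:local}}

On either side of $x_0$, the increments of $Z_j$ have the law of an initial segment of $Z_j$, up to sign. So it suffices to treat $x_0=0$.

Let $S(s)=\sup_{x\le\min\{s,1\}}|Z_j(x)|$. The process $Z_j(x)/(1-x)$ is a martingale, and $\E Z_j(x)^4\le3x^2/j^2+x/j^3$. Apply Doob's inequality on $[0,\frac12]$, and by symmetry on $[\frac12,1]$. This gives
\[
\E\,S(s)^4\le Cs^2/j^2\qquad\text{for }s\ge1/j .
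\]
For $\alpha\in(0,1]$, put $s_l=2^l/(\alpha^2j)$. Then
\[
\sup_x\big(|Z_j(x)|-\alpha x\big)\le S(s_0)+\sum_{l\ge1}\big(S(s_l)-\alpha s_{l-1}\big)^+ .
\]
The first term has expectation at most $C/(\alpha j)$. Since $(S-y)^+\le S^4/y^3$, the $l$-th summand has expectation at most $C2^{-l}/(\alpha j)$. Thus
\[
\E|Z_j(X)|\le\alpha\,\E X+C/(\alpha j).
\]
Choose $\alpha=\min\{1,(j\,\E X)^{-1/2}\}$. \qed

\subsection{Proof of Lemma~\ref{lem:coupling}}

We use two published results.

\emph{Mason and van Zwet \cite{MvZ}.} There are absolute constants $C_1,C_2,C_3>0$ and, for every $j$, a coupling of $Z_j$ with a Brownian bridge $W$ such that, for all $1\le d\le j$ and all real $z$,
\[
\Pr\Big[\sup_{x\le d/j}\big|jZ_j(x)-\sqrt j\,W(x)\big|>C_1\ln d+z\Big]\le C_2e^{-C_3z}.
\]
The same bound holds for the supremum over $x\ge1-d/j$.

\emph{The mean central limit theorem \cite{Goldstein}.} A sum of i.i.d.\ centered variables $V_l$ can be coupled with a centered Gaussian of the same variance so that their expected distance is at most $\E|V_1|^3/\E V_1^2$. For centered Bernoulli variables this ratio is at most $1$.

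\paragraph{The case $x_0\in\{0,1\}$.}
Use the first coupling. Let $G_l$ be the larger of the two suprema for $d=\min\{2^l,j\}$. Put
\[
\xi=G_0+\sum_{l\ge1}\Big(G_l-\tfrac18\,2^{(l-1)/2}\Big)^+ .
\]
Each $G_l$ exceeds $C_1l\ln2$ by a variable with a uniform exponential tail, so $\E\xi\le C$. To obtain the claimed bound at $x$, use the least $l\ge0$ with $j\min\{x,1-x\}\le2^l$.

\paragraph{The case $0<x_0<1$.}
Let $J$ be the number of uniform variables in $[0,x_0]$. Couple $J$ with $W(x_0)$ so that
\[
\rho=\big|J-jx_0-\sqrt j\,W(x_0)\big|
\]
has expectation at most $1$. Condition on $J$ and $W(x_0)$. For $x=yx_0$ with $y\in[0,1]$,
\[
jZ_j(x)=JZ'_J(y)+y(J-jx_0),\qquad
\sqrt j\,W(x)=\sqrt{jx_0}\,W'(y)+y\sqrt j\,W(x_0).
\]
Here $Z'_J$ is a uniform empirical process and $W'$ is a standard Brownian bridge. Couple these two as in the first case, with error variable $\xi'$. If $J=0$, take $JZ_J'=0$ and $\xi'=0$.

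Let $\zeta=|\sqrt J-\sqrt{jx_0}|$, so that $\E\zeta^2\le\Var(J)/(jx_0)\le1$. Since $d(x,x_0)=x_0\min\{y,1-y\}$, we have
\[
\sqrt{J\min\{y,1-y\}}\le\sqrt{j\,d(x,x_0)}+\zeta .
\]
Therefore, for $x\le x_0$,
\[
\big|jZ_j(x)-\sqrt j\,W(x)\big|\le\tfrac18\sqrt{j\,d(x,x_0)}+\xi'+\zeta+\zeta\|W'\|_\infty+\rho .
\]
The last four terms do not depend on $x$ and have bounded expectation. The interval $[x_0,1]$ is handled symmetrically, and conditionally independently, using the other $j-J$ points. Adding the two error variables gives $\xi$. \qed

\end{document}
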